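\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}

\title[Tangent cones of collapsing Ricci-flat manifolds]{Uniqueness of tangent cones at infinity for collapsing Ricci-flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

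\begin{document}

\begin{abstract}
We prove that a complete Ricci-flat manifold of any dimension with quadratic curvature decay and uniform volume growth of order $m$ has only one tangent cone at infinity. When $m>2$, this is the cone over an Einstein orbifold, and the end of the manifold fibers over it with compact flat fibers that converge. The volume growth need not be Euclidean, and nothing is assumed about holonomy, symmetry or integrability.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Let $(M^n,g)$ be a complete noncompact Ricci-flat manifold, fix $p\in M$, and set $r=1+d(p,\cdot)$. For any $R_i\to\infty$, the spaces $(M,R_i^{-2}g,p)$ subconverge in the Gromov-Hausdorff sense, and the limits are called tangent cones at infinity. When the volume growth is Euclidean, they are metric cones, \cite{ChC}. When it is slower, the blow-downs collapse. There is then no general reason for a limit to be a cone or to solve the Einstein equation, and Hattori, \cite{Ha}, found a Ricci-flat $4$-manifold with infinitely many different limits.

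We say that $M$ has \emph{quadratic curvature decay} if
\begin{equation}\label{e:curv}
|\Rm|\leq C\,r^{-2}\,,
\end{equation}
and \emph{uniform volume growth of order} $m>0$ if, for some constant $V$,
\begin{equation}\label{e:vol}
V^{-1}s^m\leq \Vol(B_s(x))\leq V\,s^m\quad\text{for all $x\in M$ and $s\geq1$}\,.
\end{equation}
Euclidean volume growth is the case $m=n$. A basic question is whether these two conditions determine the geometry at infinity when $m<n$. We show that they do.

\begin{Thm}[Uniqueness]\label{t:main}
Let $M^n$ be a complete Ricci-flat manifold with quadratic curvature decay and uniform volume growth of order $m$. Then the tangent cone at infinity is unique and is an $m$-dimensional metric cone. If $m>2$, then its cross-section is a closed connected Einstein orbifold $(N,g_N)$ with $\Ric=(m-2)\,g_N$.
\end{Thm}

The proof describes the metric on the whole end. In the next statement, a tensor is $\cO(\phi)$ if, for every $j\geq 0$, its $j$-th covariant derivative is $O(\phi\,r^{-j})$. It is $\cO(r^{-\infty})$ if it is $\cO(r^{-a})$ for all $a$.

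\begin{Thm}[Structure at infinity]\label{t:structure}
Suppose in addition that $m>2$, and set $k=n-m$. Outside a compact set, $M$ is a Seifert fibration over $(\rho_0,\infty)\times N$ whose fibers are compact flat $k$-manifolds. On local finite covers, where the fibers are tori with connection forms $\theta^a$,
\begin{equation}
g=g_X+H_{ab}\,\theta^a\theta^b+\cO(r^{-\infty})\,,
\end{equation}
where $g_X$ and $H$ are pulled back from the base. There are $\beta>0$ and a locally constant inner product $H_\infty$ so that, for every $\epsilon>0$,
\begin{gather}
g_X=d\rho^2+\rho^2g_N+\cO\big((\log r)^{-\beta}\big)\,,\label{e:rate1}\\
H-H_\infty=\cO(r^{-1+\epsilon})\,,\qquad d\theta^a=\cO(r^{-2+\epsilon})\,.\label{e:rate2}
\end{gather}
\end{Thm}

The Taub-NUT metric shows that the exponents in \eqref{e:rate2} are sharp up to $\epsilon$. When the fibers are circles, ends of this kind are called asymptotically locally conical, or ALC.\footnote{A polynomial rate in \eqref{e:rate1} is often part of the definition. We prove only a logarithmic rate.} In that case it is enough to know the volume of balls about one point:

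\begin{Cor}\label{c:circle}
Let $M^n$, $n\geq4$, be a complete Ricci-flat manifold with quadratic curvature decay and $\Vol(B_s(p))\geq c\,s^{n-1}$ for $s\geq1$. If the injectivity radius is bounded above on $M$, then Theorems \ref{t:main} and \ref{t:structure} hold with $m=n-1$.
\end{Cor}

There are many examples with $2<m<n$. Besides the Taub-NUT and Schwarzschild metrics, they include the ALC $G_2$ manifolds of \cite{FHN1}, \cite{FHN2}, the $\mathrm{Spin}(7)$ metrics on Seifert bundles of \cite{F}, and those on $\TT^2$-bundles of \cite{Ca}. In these constructions the asymptotic model is prescribed at the outset. The cones in the special holonomy examples are typically not flat, so the curvature decays exactly quadratically.

\vskip2mm
For $m=n$, uniqueness was shown by Cheeger and Tian, \cite{ChT}, under an integrability hypothesis. Colding and Minicozzi, \cite{CM}, removed this hypothesis and required only that one cross-section be smooth. Yan and Zhu, \cite{YZ}, have studied the cylindrical analog for linear volume growth.

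In dimension four, \eqref{e:curv} alone implies uniqueness. This is due to Sun and Zhang, \cite{SZ}, for hyperk\"ahler metrics and to Li and Zhang, \cite{LZ}, in general. All cones in that dimension are flat, and the proofs use this.

For $2<m<n$ and $n\geq 5$, the earlier results that we know of require faster than quadratic decay. Under an integrable improvement of \eqref{e:curv}, Kasue, \cite{K}, proved uniqueness without the Einstein equation. Minerbe, \cite{Mi}, obtained circle fibrations over flat cones assuming also control of the holonomy of short loops, and Chen and Li, \cite{CL}, obtained torus fibrations. The closest statement to ours is that of Niikura, \cite{N}, who assumes \eqref{e:vol}, $|\Rm|=O(r^{-3})$ and a holonomy bound. Theorems \ref{t:main} and \ref{t:structure} remove the holonomy hypothesis and reach the critical rate of decay, at which non-flat cones appear.

We make no claim when \eqref{e:vol} fails. Uniformity in $x$ excludes, for instance, the quotient of $\RR^{n-1}\times\RR$ by an irrational screw motion, whose tangent cone has smaller dimension than its order of volume growth.

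\subsection{Outline of the proof}

Collapse creates two difficulties. First, the $n$-dimensional monotonicity formulas are not sharp on an $m$-dimensional cone, so they do not force the blow-downs to be cones. Second, the space $X$ that $M$ collapses to is not Ricci-flat. It satisfies Einstein's equation coupled to the metric $H$ on the fibers and the curvature $F=d\theta$ of the fibration. A priori, these fields are as large as the curvature of $X$ allows, and $F$ contributes with both signs.

We first construct $X$ and show that $g$ is invariant along the fibers to infinite order. The volume of the fibers is then a bounded function whose Laplacian is a positive multiple of $|F|^2$. It follows that
\begin{equation}
\int_X r^{2-m}\,|F|^2<\infty\,.
\end{equation}
After a conformal change, this is exactly the error in the \emph{$m$-dimensional} version of Colding's monotonicity formula for the Green's function, \cite{C}. Thus the blow-downs are cones, and a Bochner argument shows that they are Ricci-flat. A Liouville theorem for forms on these cones then gives polynomial decay for $dH$ and $F$.

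It remains to rule out a slow drift of the cross-section. For this we use the method of \cite{CM}: the tail of the monotone quantity is compared with an Einstein-Hilbert functional on the level sets of the Green's function, and a Lojasiewicz-Simon inequality, \cite{S}, turns the comparison into a rate. We need this on an orbifold and with error terms, so we give the proofs. A nonlinear comparison lets us use the ordinary Einstein-Hilbert functional in place of the weighted one in \cite{CM}.

\subsection{Conventions}

The positive constants $c$ and $C$ depend on $M$ and may vary. Estimates are asserted only for large $r$. We write $\equiv$ for equality up to $\cO(r^{-\infty})$, and $*$ for a bilinear expression with $\cO(1)$ coefficients. Orbifolds are effective and may have mirror points. By elliptic regularity on local covers, \eqref{e:curv} gives $\Rm=\cO(r^{-2})$.

\section{Uniqueness of the tangent cone}\label{s:proof}

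In this section we prove the theorems for $m>2$, assuming Proposition \ref{p:fib} and the five properties in subsection \ref{ss:five}. These are proven in Sections \ref{s:fib}--\ref{s:LS}. Section \ref{s:rest} treats $m\leq2$ and Corollary \ref{c:circle}.

\subsection{The base}

The following holds for every $m>0$. Write $\TT^k=\RR^k/\ZZ^k$.

\begin{Pro}\label{p:fib}
The number $k=n-m$ is an integer. Outside a compact subset of $M$ there are a metric $\bar g\equiv g$ and a Riemannian submersion onto an $m$-dimensional orbifold $(X,g_X)$ with the following local form. Each point $x$ with $r(x)$ large is the center of a \emph{chart}, that is, a local isometry $D\times\TT^k\to(M,\bar g)$, where $D\subset\RR^m$ is a ball of radius $c\,r(x)$. It maps each torus onto a fiber, and in it
\begin{equation}\label{e:KK}
\bar g=g_X+H_{ab}\,\theta^a\theta^b\,,\qquad\theta^a=dt^a+A^a\,.
\end{equation}
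The coefficients of $\bar g$ are independent of $t\in\TT^k$, are uniformly positive definite, and have $j$-th derivatives at most $C_j\,r^{-j}$ for all $j\geq0$. Under a change of charts the fields $\partial_{t_a}$ transform by $GL(k,\ZZ)$.
\end{Pro}

Define
\begin{equation}
u=(\det H)^{1/2}\,,\quad f=\log u\,,\quad J=H^{-1}dH\,,\quad F^a=d\theta^a\,.
\end{equation}
Then $u$ and $f$ are functions on $X$, with $2\,df=\Tr J$. The forms $J$ and $F$ take values in flat bundles over $X$,\footnote{If some changes of charts act trivially on the base, we use the subbundles that they fix.} and their norms are computed with $H$. The proposition gives
\begin{equation}\label{e:apriori}
c\leq u\leq C\,,\qquad J,\,F=\cO(r^{-1})\,,\qquad \Rm_{g_X}=\cO(r^{-2})\,.
\end{equation}
The fibers have bounded diameter, so $r$ is defined on $X$ up to a bounded error, and $M$ and $X$ have the same tangent cones at infinity. The fibers also have volume between $c$ and $C$; the lower bound holds since they have bounded second fundamental form and the injectivity radius of $M$ is bounded below (see Section \ref{s:fib}). Hence balls in $X$ of radius $s\in[1,c\,r]$ have volume comparable to $s^m$, and $\{r\leq R\}$ has volume at most $C\,R^m$.

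We will often use the following consequence of the inequality $\|\phi-\int\phi\|_{C^0}\leq C_j\|\partial^j\phi\|_{C^0}$ on $\TT^k$:
\begin{enumerate}
\item[($\star$)] A function on $D\times\TT^k$ that is $\cO(r^a)$ for some $a$ differs from its average over $\TT^k$ by $\cO(r^{-\infty})$.
\end{enumerate}

\subsection{The Green's function}

Assume now that $m\geq3$. Unless stated otherwise, $X$ will carry the metric
\begin{equation}
\hat g=u^{\frac{2}{m-2}}\,g_X\,,
\end{equation}
which obeys the same curvature and volume bounds. On functions pulled back from $X$, we have $\Delta_{\bar g}=u^{2/(m-2)}\Delta_{\hat g}$.

By \cite{LY}, the minimal positive Green's function of $M$ with pole $p$ is comparable to $\int_r^\infty s\,\Vol(B_s(p))^{-1}ds$, and so to $r^{2-m}$. Interior estimates on the covers $D\times\RR^k$ show that it is $\cO(r^{2-m})$. Let $G$ be its average over the fibers. By ($\star$), $\Delta G\equiv0$ on $X$. Set
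\begin{equation}
b=G^{\frac1{2-m}}\,,\qquad w=|\nabla b|\,,\qquad U=\Hess_{b^2}-2\,w^2\hat g\,.
\end{equation}
Thus $b$ is comparable to $r$, $b=\cO(r)$ and $U=\cO(1)$. On the logarithmic scale $s=\log b$, define
\begin{equation}
Q(s)=\int_{b\geq e^s}b^{-m}\,|U|^2\,,\qquad T(s)=Q(s)+e^{-s}\,,
\end{equation}
and define $\eta>0$ by
\begin{equation}\label{e:eta}
\eta(s)^2=T(s-1)-T(s+1)\,.
\end{equation}
Note that $e^{-s}\leq\eta(s)^2$.

Let $h_s$ be the metric that $e^{-2s}\hat g$ induces on $\Sigma_s=\{b=e^s\}$. Let $\bar w(s)$ be the mean of $w$ on $\Sigma_s$, and put $\hat h_s=\bar w^2h_s$. For a metric $h$ on a closed $(m-1)$-dimensional orbifold, with scalar curvature $R_h$, set
\begin{equation}
\cS(h)=\int\big(R_h-(m-2)(m-3)\big)\,dv_h\,,\qquad \cE(h)=\Ric_h-(m-2)\,h\,.
\end{equation}

\subsection{Five properties}\label{ss:five}

The $C^j$ norms below are scale invariant.

\begin{enumerate}
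\item $Q$ is finite and $r\,(|J|+|F|)\to0$. For any $s_i\to\infty$, a subsequence of $(X,e^{-2s_i}\hat g)$ converges smoothly, away from the vertex, to a Ricci-flat cone over a closed connected orbifold. Moreover, $e^{-s_i}b$ converges to a positive multiple of the distance to the vertex.
\item $J$ and $F$ are $\cO(r^{-2+\epsilon})$ for every $\epsilon>0$, and $\Ric_{\hat g}=\cO(r^{-3})$.
\item For every $j$, along $\Sigma_s$ we have
\begin{equation}
\|U\|_{C^j}+\|w-\bar w\|_{C^j}+\|\cE(\hat h_s)\|_{C^j}\leq C_j\,\eta(s)\,.
\end{equation}
\item $\cS(\hat h_s)$ has a limit $\cS_\infty$, and
\begin{equation}
T(s)\leq C\,|\cS(\hat h_s)-\cS_\infty|+C\,\eta(s)^2\,.
\end{equation}
\item If $\cE(h_0)=0$, then there are $\vartheta\in(0,1)$ and $C$ so that every smooth $h$ that is $C^6$ close to $h_0$ satisfies
\begin{equation}
|\cS(h)-\cS(h_0)|\leq C\,\|\cE(h)\|_{C^1}^{1+\vartheta}\,.
\end{equation}
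\end{enumerate}

By (1), for large $s$ we have $w\geq c$, the level sets $\Sigma_s$ are smooth and connected, and the family $(\Sigma_s,\hat h_s)$ is smoothly precompact.

\subsection{Decay}

\begin{Pro}\label{p:decay}
There is $\beta>0$ so that $\eta(s)+\int_s^\infty\eta\leq C\,s^{-\beta}$.
\end{Pro}

\begin{proof}
We claim that, for some $\vartheta\in(0,1)$ and all large $s$,
\begin{equation}\label{e:unif}
|\cS(\hat h_s)-\cS_\infty|\leq C\,\eta(s)^{1+\vartheta}\,.
\end{equation}
Otherwise there are $s_i\to\infty$ where this fails with $C=i$ and $\vartheta=1/i$. By (1) and (4), a subsequence of $\hat h_{s_i}$ converges up to diffeomorphism to some $h_0$ with $\cE(h_0)=0$ and $\cS(h_0)=\cS_\infty$. Since $\eta\to0$, this contradicts (3) and (5).

Set $\gamma=2/(1+\vartheta)\in(1,2)$. Combining (4), \eqref{e:unif} and the monotonicity of $T$ gives
\begin{equation}
T(s+1)^{\gamma}\leq C\,\big(T(s-1)-T(s+1)\big)\,.
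\end{equation}
Let $T_j=T(2j)$ for large $j$. If $T_{j+1}\geq T_j/2$, then
\begin{equation}
T_{j+1}^{1-\gamma}-T_j^{1-\gamma}\geq(\gamma-1)\,T_j^{-\gamma}\,(T_j-T_{j+1})\geq c\,.
\end{equation}
If not, the same difference is at least $(2^{\gamma-1}-1)\,T_j^{1-\gamma}\geq c$. Summing over $j$ gives $T(s)\leq C\,s^{-1-2\beta}$, where $1+2\beta=1/(\gamma-1)>1$. This bounds $\eta(s)$. Moreover, by \eqref{e:eta},
\begin{equation}
\Big(\int_s^{2s}\eta\Big)^2\leq s\int_s^\infty\eta^2\leq2\,s\,T(s-1)\leq C\,s^{-2\beta}\,.
\end{equation}
Summing over dyadic intervals completes the proof.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:structure} for $m>2$, assuming (1)--(5)]
The flow of $b\,w^{-2}\nabla b$ identifies the end of $X$ with $[s_0,\infty)\times N$, where $N=\Sigma_{s_0}$. With $\nu=\nabla b/w$, the definition of $U$ and \eqref{e:dw} give
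\begin{equation}
\hat g=w^{-2}db^2+b^2h_s\,,\quad\partial_sh_s=(b\,w)^{-2}\,U|_{\Sigma_s}\,,\quad\partial_sw^2=U(\nu,\nu)\,.
\end{equation}
By (3), $\partial_sh_s$ and $\partial_sw$ are at most $C_j\,\eta(s)$ in the $C^j$ norm of $h_s$. Since $\eta$ is integrable, the metrics $h_s$ are uniformly equivalent. Gronwall's inequality and induction on $j$ give the same for their $C^j$ norms. Proposition \ref{p:decay} now shows that $h_s\to h_\infty$ and $w\to w_\infty$ smoothly at the rate $s^{-\beta}$, and that their $s$-derivatives decay at this rate. By (3), $w_\infty$ is constant and $g_N=w_\infty^2h_\infty$ satisfies $\cE(g_N)=0$.

By (2), $H$ converges along the flow lines at the rate $r^{-1+\epsilon}$. The limit $H_\infty$ is locally constant since $r\,|J|\to0$. In particular, $u=u_\infty+\cO(r^{-1+\epsilon})$ for a constant $u_\infty>0$. This proves \eqref{e:rate1} and \eqref{e:rate2} with $\rho=u_\infty^{-1/(m-2)}b/w_\infty$. Finally, \eqref{e:rate1} shows that every tangent cone at infinity of $X$, and hence of $M$, is the cone over $(N,g_N)$.
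\end{proof}

\section{The fibration at infinity}\label{s:fib}

This section proves Proposition \ref{p:fib}. Approximation of collapsed metrics by invariant ones goes back to \cite{CFG}, and quantitative versions on ends appear in \cite{Mi}, \cite{CL} and \cite{SZ}. We give a direct construction that allows singular fibers and is accurate to infinite order.

\subsection{Flat limits}

By \cite{CGT}, bounded curvature and the lower bound in \eqref{e:vol} give a positive lower bound for the injectivity radius. So, if $x_i\to\infty$, a subsequence of $(M,x_i)$ converges smoothly to a flat manifold $\RR^n/\Gamma$ that satisfies \eqref{e:vol}. We call it a \emph{flat limit}; cf. \cite{N}.

\begin{Lem}\label{l:flat}
In any flat limit, the translations in $\Gamma$ form a lattice $\Lambda$ of rank $k=n-m$. It has index at most $C$, covolume between $c$ and $C$, and a basis of vectors of length at most $C$.
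\end{Lem}

\begin{proof}
By the soul theorem, $\Gamma$ preserves an affine subspace $S$ and $S/\Gamma$ is compact. Letting $s\to\infty$ in \eqref{e:vol} gives $\dim S=n-m$ and $V^{-1}\leq\omega_m\Vol(S/\Gamma)\leq V$, where $\omega_m$ is the volume of the unit ball in $\RR^m$.

Write $\RR^n=S\times S^\perp$, and let $\Gamma_0$ be the kernel of the linear action of $\Gamma$ on $S^\perp$. Fix $\sigma\in S$ and choose $e\in S^\perp$ that is not fixed by any element outside $\Gamma_0$. Only finitely many elements move $\sigma$ by less than a given amount. Among them, those outside $\Gamma_0$ move $(\sigma,t\,e)$ arbitrarily far as $t\to\infty$. Thus $\RR^n/\Gamma$, based at these points, converges to $(S/\Gamma_0)\times S^\perp$, which therefore also satisfies \eqref{e:vol}. It follows that $\omega_m\Vol(S/\Gamma_0)\leq V$, so $\Gamma_0$ has index at most $V^2$.

By Bieberbach's theorems, $\Lambda$ has rank $k$ and index at most $C(n)$ in $\Gamma_0$. This bounds its covolume from both sides. The injectivity radius bounds its nonzero vectors from below, so Mahler's compactness theorem gives the basis.
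\end{proof}

If $k=0$, then Proposition \ref{p:fib} holds with $X$ the end of $M$. Assume from now on in this section that $k\geq1$.

\subsection{Short loops}\label{ss:loops}

Fix $c_0>0$ small, and let $\tilde M_x$ be the ball of radius $c_0\,r(x)$ in $T_xM$ with the metric $\exp_x^*g$. Its coefficients are $\cO(1)$. A short geodesic loop at $x$ with initial velocity $v$ determines a local isometry $\gamma$ of $\tilde M_x$ with $\gamma(0)=v$ and $\exp_x\circ\gamma=\exp_x$; see \cite{BK}. It has the form
\begin{equation}\label{e:gamma}
\gamma(z)=\operatorname{Exp}_v(P_v\,O\,z)\,.
\end{equation}
Here $\operatorname{Exp}$ is the exponential map of $\tilde M_x$, $P_v$ is parallel transport from $0$ to $v$, and the orthogonal map $O$ is the \emph{rotation part}. The right side is smooth in $(v,O,z)$ and equals $z$ when $(v,O)=(0,1)$. The geodesic from $z$ to $\gamma(z)$ projects to a loop at $\exp_xz$, which is said to be obtained by \emph{sliding}.

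Under convergence to a flat limit, loops of bounded length converge to elements of $\Gamma$, and products are preserved. By Lemma \ref{l:flat}, the linear parts of elements of $\Gamma$ have bounded order. So there is $\tau>0$ with $\|O-1\|\geq2\tau$ on $\Gamma\setminus\Lambda$ in every flat limit. Call a loop \emph{translational} if $\|O-1\|<\tau$.

Fix a large $L$. When $r(x)$ is large, depending on $L$, the translational loops of length at most $L$ correspond to elements of $\Lambda$ in a nearby flat limit. We call $k$ such loops a \emph{basis} if they correspond to a basis of $\Lambda$; this depends only on how the loops multiply. We have:
\begin{enumerate}
\item[(a)] There is a basis of length at most $L_0$. The elements of any basis commute, their rotation parts tend to $1$ as $x\to\infty$, and $c\leq|v_1\wedge\dots\wedge v_k|\leq C$. The constants $L_0$, $c$ and $C$ do not depend on $L$.
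\item[(b)] A basis remains a basis when it is slid along a path, as long as the lengths stay below $L$.
\end{enumerate}
Here (a) is Lemma \ref{l:flat}. Statement (b) holds in flat limits, hence for paths of length at most one, and hence for all paths.

The next lemma replaces the holonomy hypotheses of \cite{Mi} and \cite{N}.

\begin{Lem}\label{l:rot}
The rotation parts of a basis of length at most $L_0$ satisfy $\|O_a-1\|\leq C/r$.
\end{Lem}

\begin{proof}
If not, there are bases at points $x_i\to\infty$ so that $\lambda_i=\max_a\|O_a-1\|$ satisfies $\lambda_i\to0$ and $\lambda_i\,r(x_i)\to\infty$. Multiply lengths in $\tilde M_{x_i}$ by $\lambda_i$. These spaces converge smoothly to $\RR^n$. By \eqref{e:gamma}, after passing to a subsequence,
\begin{equation}
\lambda_i^{-1}\big(\gamma_a(z)-z\big)\to K_a(z)=v_a+S_a\,z
\end{equation}
smoothly on compact sets. The $S_a$ are skew and $\max_a\|S_a\|=1$. The vector fields $K_a$ commute since the $\gamma_a$ do.

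For fixed $z$, slide the basis along the segment from $0$ to $z$. In the original metric the loops have bounded length, and their velocities at the endpoint converge to $K_a(z)$. By (a) and (b), $c\leq|K_1\wedge\dots\wedge K_k|\leq C$ on all of $\RR^n$. A bounded polynomial is constant, so the $K_a(z)$ span a $k$-plane $W$ that does not depend on $z$. In particular, each $S_a$ maps into $W$.

The expression $\langle S_aK_b,K_c\rangle$ is symmetric in $a,b$ because the fields commute, and it is skew in $b,c$. Therefore it vanishes, and $S_aW=0$. A skew map with image in $W$ also vanishes on $W^\perp$. Thus all $S_a$ are zero, which is a contradiction.
\end{proof}

\subsection{Periodic coordinates}

\begin{Lem}\label{l:coord}
Each $x$ with $r(x)$ large is the center of a local isometry $D\times\TT^k\to(M,g)$, with $D$ a ball of radius $c\,r(x)$, in which the coefficients of $g$ are uniformly positive definite and $\cO(1)$. At each point, the circle factors represent a basis of translational loops.
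\end{Lem}

\begin{proof}
Set $\epsilon=1/r(x)$, multiply lengths by $\epsilon$, and take a basis of original length at most $L_0$. By Lemma \ref{l:rot} and \eqref{e:gamma}, $\gamma_a(z)=z+\epsilon K_a(z)$ on a ball of fixed radius, where the $K_a$ are bounded in every $C^j$ and uniformly independent at $0$. Expanding $\gamma_a\gamma_b=\gamma_b\gamma_a$ gives $[K_a,K_b]=O(\epsilon)$ in every $C^j$.

Start from the $m$-plane orthogonal to the $K_a(0)$ and follow the flows of the $K_a$ in turn. This gives uniformly controlled coordinates $z=(y,t)$ on $\{|y|,|t|<10\,c\}$ with $K_a=\partial_{t_a}+O(\epsilon)$. Identify $q\in\ZZ^k$ with the vector $(0,q)$, and write $\gamma^q=\gamma_1^{q_1}\cdots\gamma_k^{q_k}$. Each factor differs from a translation by $O(\epsilon^2)$, so
\begin{equation}
\gamma^q(z)=z+\epsilon\,q+O(\epsilon)\quad\text{when $|y|,|t|<3c$ and $|\epsilon\,q|\leq5c$}\,.
\end{equation}
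The $\gamma^q$ are isometries, so they are uniformly bounded in every $C^j$. By interpolation, the error is $O(\epsilon^{1/2})$ in every $C^j$.

Let $\chi(t)\geq0$ be a fixed smooth function supported in $|t|<c$ with $\chi(0)>0$. For $|y|,|t|<2c$, set
\begin{equation}
z'(z)=\frac{\sum_q\chi(\gamma^qz)\,(\gamma^qz-\epsilon\,q)}{\sum_q\chi(\gamma^qz)}\,,
\end{equation}
summing over $|\epsilon\,q|\leq5c$. There are $O(\epsilon^{-k})$ terms and the denominator is comparable to $\epsilon^{-k}$. Hence $z'-z=O(\epsilon^{1/2})$ in every $C^j$, and $z'$ is a coordinate system. The terms with $|\epsilon\,q|\geq4c$ vanish, so shifting $q$ gives exactly $z'\circ\gamma_a=z'+\epsilon\,e_a$. Thus $\exp_x$ is periodic in the coordinates $z'$. Recentering and undoing the scaling gives the map, and the last claim follows from (b).
\end{proof}

By ($\star$), in these coordinates $g\equiv g^\flat$, where $g^\flat$ is the average of $g$ over translations in $t$.

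\subsection{Canonical tori}

The translations in different coordinate systems need not agree. We replace them by an action that is determined by $g$ alone.

Given an immersion $\phi$ of $\TT^k$ into a Riemannian manifold, give $\TT^k$ the flat metric obtained by averaging the induced metric over translations. Let $\tau(\phi)$ be the tension field of $\phi$. Let $\Pi_\phi$ be the spectral projection onto the eigenvalues less than $\mu$ of the connection Laplacian on vector fields along $\phi$. We fix $\mu>0$ below half of the first nonzero eigenvalue of all the flat tori that arise from Lemma \ref{l:coord}. Call $\phi$ \emph{balanced} if
\begin{equation}
\Pi_\phi\,\tau(\phi)=\tau(\phi)\,.
\end{equation}
This condition is preserved by affine automorphisms of $\TT^k$ and by local isometries of the target.

\begin{proof}[Proof of Proposition \ref{p:fib}]
Work in the coordinates of Lemma \ref{l:coord}, within a bounded distance of one torus. There $g$ and $g^\flat$ are $O(1/r)$ close in every $C^j$ to a constant coefficient metric $g_0$, which lies in a fixed compact family.

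For a metric $g'$ near $g_0$, consider maps $\phi(t)=z+t+\xi(t)$, where $\xi:\TT^k\to\RR^n$ is small in $C^{2,\alpha}$ and $\xi(0)=0$. Let $\Pi_0$ be averaging over $\TT^k$. Then $\Pi_\phi$ has rank $n$ and is close to $\Pi_0$, so $\phi$ is balanced exactly when
\begin{equation}\label{e:bal}
(1-\Pi_0)(1-\Pi_\phi)\,\tau(\phi)=0\,.
\end{equation}
At $(g',\xi)=(g_0,0)$, the linearization in $\xi$ is the flat Laplacian. This is an isomorphism from $\{\xi\in C^{2,\alpha}:\xi(0)=0\}$ to the $C^\alpha$ functions with mean zero. The implicit function theorem gives a unique small solution $\xi(z,g')$. The same argument works in $C^{j,\alpha}$, and the solution has any prescribed number of bounded derivatives in $(z,g')$ if $g'$ is measured in a high enough $C^l$ norm.

For $g'=g^\flat$ and $\xi=0$, the tension field is constant and the connection Laplacian has constant coefficients. It preserves the constant fields and is small on them, so they form the range of $\Pi_\phi$. Thus $\xi(z,g^\flat)=0$. Since $g\equiv g^\flat$, it follows that $\xi(z,g)$ is $\cO(r^{-\infty})$ as a function of $(z,t)$.

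Let $\phi_z$ be the balanced torus for $g$ with $\phi_z(0)=z$. Uniqueness gives $\phi_{\phi_z(t')}(t)=\phi_z(t+t')$. So $t\cdot z=\phi_z(t)$ is an action of $\TT^k$ that differs from translation by $\cO(r^{-\infty})$.

Suppose that two points, in the same or in different coordinate systems, have the same image in $M$. The transition map lifts to an isometry between large balls in the covers $D\times\RR^k$. It intertwines the two actions of $\ZZ^k$ by a bounded element of $GL(k,\ZZ)$, since both represent bases of translational loops. It is close to an affine map, since both metrics have almost constant coefficients. It therefore carries $\phi_z$, after reparametrization, to a small solution of \eqref{e:bal} in the second system. By uniqueness, the two actions agree up to this element of $GL(k,\ZZ)$.

Consequently, the orbits project to the leaves of a foliation, and the averages of $g$ over the actions define a single metric $\bar g\equiv g$. The foliation is Riemannian for $\bar g$ and has compact leaves, so its leaf space is a Riemannian orbifold $X$, \cite[Chapter 3]{Mo}. The change of variables $(y,t)\mapsto t\cdot(y,0)$ is within $\cO(r^{-\infty})$ of the identity and turns the action into translation. This gives the charts.
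\end{proof}

\section{Blow-downs of the base}\label{s:blow}

Here we prove property (1). Since $\Ric_{\bar g}\equiv0$, the formulas in Appendix \ref{a:KK} give the following system on $(X,\hat g)$:
\begin{gather}
\Delta f\equiv\tfrac14\,u^{\frac2{m-2}}\,|F|^2\,,\label{e:f}\\
\Ric\equiv\tfrac14\Tr(J\otimes J)+\tfrac1{m-2}\,df\otimes df+F*F\,,\label{e:ric}\\
dJ=-J\wedge J\,,\quad\dv J\equiv F*F\,,\qquad dF=0\,,\quad\dv F\equiv J*F\,.\label{e:JF}
\end{gather}
Each $J(v)$ is self-adjoint for $H$, so $\Tr(J\otimes J)(v,v)=|J(v)|^2$.

\begin{Lem}\label{l:int}
We have
\begin{equation}\label{e:int}
\int_Xb^{2-m}\,\big(|df|^2+|F|^2+|J(\nabla b)|^2\big)+\int_Xb^{-m}\,|U|^2<\infty\,.
\end{equation}
\end{Lem}

\begin{proof}
Let $\zeta$ be a cutoff function of $b$ that equals one on $[2R_0,R]$ and is supported in $[R_0,2R]$, with $\zeta=\cO(1)$ uniformly in $R$. Here $R_0$ is fixed and $R\to\infty$.

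Choose $C_0$ with $f+C_0\geq1$ and set $\psi=(f+C_0)^2$. This function is bounded, and \eqref{e:f} gives
\begin{equation}
\Delta\psi\geq2\,|df|^2+c\,|F|^2-\cO(r^{-\infty})\,.
\end{equation}
On the outer annulus, which has volume $O(R^m)$, we have $\Delta(\zeta G)=O(R^{-m})$. Since $\Delta G\equiv0$, the integral $\int\zeta G\,\Delta\psi=\int\psi\,\Delta(\zeta G)$ is bounded independently of $R$. This handles $df$ and $F$.

Next, Colding's formula \eqref{e:colding} and \eqref{e:ric} give
\begin{equation}
2\,\Delta(Gw^2)\geq b^{-m}|U|^2+b^{2-m}|J(\nabla b)|^2-C\,b^{2-m}|F|^2-\cO(r^{-\infty})\,.
\end{equation}
The negative terms are integrable. Since $Gw^2=O(r^{2-m})$, the integral $\int\zeta\,\Delta(Gw^2)=\int Gw^2\,\Delta\zeta$ is bounded, and the lemma follows.
\end{proof}

\begin{proof}[Proof of (1)]
The tensors $b\,df$, $b\,F$, $b\,J(\nabla b)$ and $U$ are $\cO(1)$. If one of them has norm at least $\epsilon$ at a point, it has norm at least $\epsilon/2$ on a ball of radius $c\,\epsilon\,r$. That ball contributes a definite amount to \eqref{e:int}. So all four tend to zero at infinity.

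The rescalings of $X$ have local bounds on all derivatives of the curvature and local lower volume bounds. Under these conditions orbifolds subconverge smoothly; see \cite[Section 4]{KL}. We may assume that the rescaled $b$ and the locally defined $H$ converge as well. In the limit, $b$ is a proper function to $(0,\infty)$, and $df$, $F$, $J(\nabla b)$ and $U$ vanish.

By \eqref{e:dw}, $w$ is constant on each component. It is not zero, since $b$ takes arbitrarily small values on the component, as one sees by following a minimizing geodesic toward $p$. The function $\rho=b/w$ satisfies $|\nabla\rho|=1$ and $\Hess_{\rho^2}=2\hat g$. So each component is a cone over a closed orbifold $N$.

The cone has $\Ric\geq0$ by \eqref{e:ric}, so $\Ric_N\geq m-2$. The equation $\dv J=0$ says that $H$ is locally a harmonic map to $GL(k,\RR)/O(k)$, which has nonpositive curvature. Since $J(\nabla\rho)=0$, it restricts to a harmonic map on $N$. The Bochner formula of \cite{ES} gives $\Delta_N|J|^2\geq2(m-2)|J|^2$, and $|J|^2$ is globally defined. Hence $J=0$, and the cone is Ricci-flat by \eqref{e:ric}.

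Since this holds for every sequence, $r\,|J|\to0$ and $w\geq c$ for large $b$. Thus the end of $X$ is the product of an interval and a level set of $b$. By the splitting theorem, $M$ has only one end, as $m>1$. So the level sets are connected.
\end{proof}

\section{Decay of the fiber geometry}\label{s:fiber}

To prove (2), we rule out solutions of the linearization of \eqref{e:JF} that decay at nearly the scale invariant rate $1/r$. The eigenvalue bounds used for this are standard; cf. \cite{ChT}.

\begin{Lem}\label{l:liouville}
Let $N$ be a closed orbifold of dimension $m-1\geq2$ with $\Ric=m-2$, and let $0<\delta<1$. Let $\omega$ be a closed and coclosed $q$-form on the punctured cone over $N$, with values in a flat Euclidean bundle, where $q=1$ or $2$. If
\begin{equation}
|\omega|\leq C\,\rho^{-1}\max\{\rho^\delta,\rho^{-\delta}\}\,,
\end{equation}
then $\omega=0$.
\end{Lem}

\begin{proof}
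Set $s=\log\rho$ and write $\omega=ds\wedge\alpha+\sigma$, where $\alpha(s)$ and $\sigma(s)$ are forms on $N$. The hypotheses become
\begin{gather}
\sigma'=d\alpha\,,\quad d\sigma=0\,,\quad d^*\alpha=0\,,\quad\alpha'+(m-2q)\,\alpha=d^*\sigma\,,\label{e:first}\\
|\alpha|+|\sigma|\leq C\,e^{(q-1)s+\delta|s|}\,.\label{e:growth}
\end{gather}
Thus $\alpha''+(m-2q)\,\alpha'=d^*d\,\alpha$. The component of $\alpha$ with eigenvalue $\mu>0$ is a combination of two exponentials $e^{\lambda s}$, where
\begin{equation}\label{e:roots}
\lambda^2+(m-2q)\,\lambda=\mu\,.
\end{equation}
By \eqref{e:growth}, it vanishes unless some root has $|\lambda-(q-1)|\leq\delta$.

Let $q=2$. For a coclosed $1$-form, integrating the square of the symmetric part of $\nabla\alpha$ gives $\int|\nabla\alpha|^2\geq\int\Ric(\alpha,\alpha)$. The Bochner formula then gives $\mu\geq2(m-2)$. The left side of \eqref{e:roots} is smaller than this for $0<\lambda<2$. So $\alpha=0$ and $\sigma$ is independent of $s$. Letting $s\to-\infty$ in \eqref{e:growth} gives $\sigma=0$.

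Let $q=1$. The Lichnerowicz estimate, whose proof is unchanged with flat coefficients, gives $\mu=0$ or $\mu\geq m-1$. The left side of \eqref{e:roots} is smaller than $m-1$ for $|\lambda|<1$. By \eqref{e:first}, the component with $\mu=0$ is a multiple of $e^{(2-m)s}$, which \eqref{e:growth} excludes. So $\alpha=0$. Then $\sigma$ is a harmonic $1$-form on $N$, and it vanishes since $\Ric>0$.
\end{proof}

\begin{proof}[Proof of (2)]
Set $a(s)=\max_{\Sigma_s}b\,(|J|+|F|)$, which tends to zero by (1). Fix $\delta\in(0,1)$, and suppose that $e^{\delta s_i'}a(s_i')\to\infty$ along some sequence. Let $s_i$ maximize $a(s)\,e^{-\delta|s-s_i'|}$ over $s\geq s_0$. Then
\begin{equation}\label{e:pick}
a(s)\leq a(s_i)\,e^{\delta|s-s_i|}\ \text{ for all $s\geq s_0$}\,,\qquad e^{\delta s_i}a(s_i)\to\infty\,.
\end{equation}
In particular $s_i\to\infty$.

Rescale by $e^{-s_i}$ and pass to a limit cone using (1). The transition matrices of the flat bundles lie in a finite subset of $GL(k,\ZZ)$, so we may assume that the bundles converge. Their limits are Euclidean since $r\,|J|\to0$.

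Divide the rescaled $J$ and $F$ by $a(s_i)$. By \eqref{e:pick}, the resulting forms are locally bounded, and the sum of their norms has maximum one on $\Sigma_{s_i}$. In the equations \eqref{e:JF} for them, the quadratic terms tend to zero since $a(s_i)\to0$. The $\cO(r^{-\infty})$ terms tend to zero since $a(s_i)\geq e^{-s_i}$. Interior $L^p$ estimates for $d+d^*$ give locally uniform subconvergence to closed and coclosed forms that are not both zero. By \eqref{e:pick}, this contradicts Lemma \ref{l:liouville}.

Thus $|J|+|F|\leq C_\delta\,r^{-1-\delta}$ for all $\delta<1$. Interpolation with \eqref{e:apriori} gives the bounds on derivatives, and \eqref{e:ric} gives the bound on $\Ric$.
\end{proof}

\section{The level sets and properties (3) and (4)}\label{s:level}

We work in the metric $e^{-2s}\hat g$ near $\Sigma_s$. By (1), its geometry is uniformly controlled. By (2), its Ricci curvature is $O(e^{-s})$, and so $O(\eta^2)$, in every $C^j$. The second fundamental form of $\Sigma_s$ is
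\begin{equation}\label{e:II}
\mathrm{II}=w\,h_s+\frac{1}{2w}\,U|_{\Sigma_s}\,.
\end{equation}

\begin{proof}[Proof of (3)]
As in \cite{CM}, the point is that $U$ satisfies a linear elliptic system, namely \eqref{e:ellU}. Its coefficients are uniformly bounded in every $C^j$, and its inhomogeneous term is $O(e^{-s})$. The $L^2$ norm of $U$ on $\{|\log b-s|\leq1\}$ is at most $C\,\eta$. Interior estimates give $\|U\|_{C^j}\leq C_j\,\eta$.

By \eqref{e:dw}, the same bound holds for $dw$. It then holds for $w-\bar w$, since $\Sigma_s$ is connected and has bounded diameter. By \eqref{e:radial}, it also holds for the radial curvature $R(\cdot,\nu)\nu$. The Gauss equation and \eqref{e:II} now give $\Ric_{h_s}=(m-2)\,\bar w^2h_s+O(\eta)$ in every $C^j$. This is the bound for $\cE(\hat h_s)$.
\end{proof}

For (4), terms that are linear in $\eta$ cannot be discarded. We will see that they cancel when $\cS(\hat h_s)$ is compared with a power of the flux
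\begin{equation}\label{e:Y}
Y(s)=\int_{\Sigma_s}\Big(w^3-\frac{w\,U(\nu,\nu)}{m-2}\Big)\,dv_{h_s}\,.
\end{equation}

\begin{proof}[Proof of (4)]
The flux of $\nabla G$ through $\Sigma_s$ is $(2-m)\int w\,dv_{h_s}$. By \eqref{e:dw}, that of $\nabla(Gw^2)$ is $(2-m)\,Y(s)$. The divergence theorem, \eqref{e:colding} and (2) therefore give constants $I$ and $Y_\infty$ with
\begin{equation}\label{e:flux}
\bar w\,\Vol(h_s)=I+O(e^{-s})\,,\qquad Y(s)-Y_\infty=\frac{Q(s)}{2(m-2)}+O(e^{-s})\,.
\end{equation}
Both constants are positive by (1).

Set $\kappa=\int_{\Sigma_s}U(\nu,\nu)\,dv_{h_s}=O(\eta)$. Since $w-\bar w$ is $O(\eta)$ and has mean zero, \eqref{e:Y} gives
\begin{equation}\label{e:Yexp}
Y=I\,\bar w^2-\frac{\bar w\,\kappa}{m-2}+O(\eta^2)\,.
\end{equation}
The Gauss equation, \eqref{e:II} and $\Tr U\equiv0$ give
\begin{equation}
R_{h_s}=(m-1)(m-2)\,w^2-(m-2)\,U(\nu,\nu)+O(\eta^2)\,.
\end{equation}
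Integrating and scaling, we get
\begin{align}
\cS(\hat h_s)&=\bar w^{m-3}\int R_{h_s}\,dv_{h_s}-(m-2)(m-3)\,\bar w^{m-1}\Vol(h_s)\notag\\
&=2(m-2)\,I\,\bar w^{m-2}-(m-2)\,\bar w^{m-3}\kappa+O(\eta^2)\,.\label{e:Sexp}
\end{align}
Now let $\Psi(y)=2(m-2)\,I\,(y/I)^{(m-2)/2}$. Inserting \eqref{e:Yexp} into $\Psi$ and expanding in $\kappa$ gives the right side of \eqref{e:Sexp}. Hence
\begin{equation}
\cS(\hat h_s)=\Psi(Y(s))+O(\eta^2)\,.
\end{equation}
So $\cS(\hat h_s)\to\cS_\infty=\Psi(Y_\infty)$. Since $\Psi'(Y_\infty)>0$, we have $|Y-Y_\infty|\leq C\,|\cS(\hat h_s)-\cS_\infty|+C\,\eta^2$. Together with \eqref{e:flux} and $e^{-s}\leq\eta^2$, this is (4).
\end{proof}

\section{A Lojasiewicz-Simon inequality on orbifolds}\label{s:LS}

Following \cite{S}, we reduce (5) to the classical inequality of Lojasiewicz, \cite{L}: if $\phi$ is real analytic near $0\in\RR^l$ and $d\phi(0)=0$, then $|\phi-\phi(0)|\leq C\,|d\phi|^{1+\vartheta}$ near $0$ for some $\vartheta\in(0,1)$. Because of (3), we need only H\"older norms. This lets us fix the gauge up to a finite dimensional error and avoid the slice theorem. The Schauder and Fredholm theory that we use holds on closed orbifolds just as on manifolds.

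\begin{proof}[Proof of (5)]
The first variation of $\cS$ is
\begin{equation}\label{e:dS}
d\cS_h(\dot h)=-\int\big\langle\cE(h)-\tfrac12(\Tr_h\cE(h))\,h,\ \dot h\big\rangle\,dv_h\,.
\end{equation}
With respect to $h_0$, let $\cB=-\dv+\frac12\,d\Tr$ be the Bianchi operator, and let $\delta^*\xi=\frac12L_\xi h_0$. We have, \cite{Be},
\begin{equation}
2\,\cB\,\delta^*=\nabla^*\nabla-\Ric\,,\qquad d\cE_{h_0}=\tfrac12\Delta_L-(m-2)-\delta^*\cB\,,
\end{equation}
where $\Delta_L$ is the Lichnerowicz Laplacian.

The operator $\cB\,\delta^*$ is elliptic and self-adjoint. Let $W_1$ be its kernel. Apply the implicit function theorem to the $W_1^\perp$ component of $\cB((\exp\xi)^*h-h_0)$, with $\xi\in W_1^\perp\cap C^{3,\alpha}$. After pulling $h$ back by a diffeomorphism near the identity, we may assume that $h$ is $C^{2,\alpha}$ close to $h_0$ and that $\cB(h-h_0)\in W_1$. This does not change $\cS(h)$, and the new value of $\epsilon=\|\cE(h)\|_{C^\alpha}$ is at most a constant times the original $\|\cE(h)\|_{C^1}$.

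The map
\begin{equation}
P(h)=\cE(h)+\delta^*\cB(h-h_0)
\end{equation}
is real analytic from $C^{2,\alpha}$ to $C^\alpha$ near $h_0$. Its linearization at $h_0$ is elliptic and self-adjoint. Let $W$ be the sum of its kernel and $\delta^*W_1$. This is a finite dimensional space of smooth tensors; let $\Pi$ be the $L^2$ projection onto $W^\perp$. The linearization of $\Pi P$ maps onto $W^\perp\cap C^\alpha$ and has finite dimensional kernel. So $\cM=\{\Pi P=0\}$ is a finite dimensional analytic submanifold near $h_0$, and there is $\tilde h\in\cM$ with
\begin{equation}
\|h-\tilde h\|_{C^{2,\alpha}}\leq C\,\|\Pi P(h)\|_{C^\alpha}=C\,\|\Pi\,\cE(h)\|_{C^\alpha}\leq C\,\epsilon\,.
\end{equation}
The equality uses the gauge condition.

On the segment from $h$ to $\tilde h$ we have $\|\cE\|_{C^\alpha}\leq C\,\epsilon$. By \eqref{e:dS}, it follows that $|\cS(h)-\cS(\tilde h)|\leq C\,\epsilon^2$, and that the differential of $\cS|_{\cM}$ at $\tilde h$ is at most $C\,\epsilon$. The classical inequality on $\cM$ gives $|\cS(\tilde h)-\cS(h_0)|\leq C\,\epsilon^{1+\vartheta}$. Adding the two bounds proves (5).
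\end{proof}

\section{Slow volume growth and circle fibers}\label{s:rest}

\subsection{The case $m\leq2$}

\begin{proof}[Proof of Theorem \ref{t:main} for $m\leq2$]
By Proposition \ref{p:fib}, $m$ is $1$ or $2$, and it suffices to consider $(X,g_X)$. If $m=1$, then each end of $X$ is a ray. There are at most two ends by the splitting theorem, so the tangent cone is a ray or a line according to their number.

Let $m=2$, so that there is one end. With $\psi$ as in Lemma \ref{l:int}, equation \eqref{e:u} gives $\dv(u\nabla\psi)\geq2u\,|df|^2-\cO(r^{-\infty})$. Integrate this against a Lipschitz cutoff at scale $R$. Since $|\nabla\psi|\leq C/r$ and the area grows quadratically, we get $\int|df|^2<\infty$. Tracing \eqref{e:hor} gives
\begin{equation}
R_{g_X}\equiv\tfrac14\,|J|^2+\tfrac34\,|F|^2-|df|^2\,,
\end{equation}
so the negative part of the curvature is integrable.

If the mirror locus is unbounded, double $X$ along it. Cut along a compact curve far out and cap off the inner boundary. The result is a complete surface with isolated cone points, each with angle at most $\pi$. Round these off, keeping the negative part of the curvature integrable. By \cite{Hu}, a complete surface with this property has finite topological type and finite total absolute curvature. In particular, there were only finitely many cone points.

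The blow-downs of a complete surface with finite total curvature converge to the cone over its ideal boundary, \cite[Section 3.7]{SST}. Here this is a flat cone, and its angle is positive because of the area growth. If we doubled, then the reflection subconverges smoothly away from the vertex to a reflection of this cone. The quotient is the sector of half the angle. In both cases the limit is independent of the sequence.
\end{proof}

\subsection{Bounded injectivity radius}

\begin{proof}[Proof of Corollary \ref{c:circle}]
We must verify \eqref{e:vol} with $m=n-1$. Take $x$ with $r=r(x)$ large, let $\tilde M_x$ be as in subsection \ref{ss:loops}, and set $\delta=c_0/100$. Let $\ell(s)$ be the number of preimages of $x$ within distance $s$ of $0$. By lifting minimizing geodesics, each point of $B_s(x)$ has at least $\ell(s)$ preimages within $2s$ of $0$, and at most $\ell(2s)$ within $s$. Hence
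\begin{equation}\label{e:count}
\frac{c\,s^n}{\ell(2s)}\leq\Vol(B_s(x))\leq\frac{C\,s^n}{\ell(s)}\quad\text{for $s\leq6\,\delta\,r$}\,.
\end{equation}
The volume hypothesis and the Bishop-Gromov inequality then give $\ell(6\,\delta\,r)\leq C\,r$.

The bound on the injectivity radius gives a loop $\gamma$ at $x$ of length at most a constant $L$. The points $\gamma^j(0)$, $j\geq0$, leave the ball of radius $10\,\delta\,r$. Otherwise they would form a finite invariant set, and $\gamma$ would fix its center of mass, which is impossible. As consecutive points are within $L$ of each other, $\ell(s)\geq c\,s$ for $s\leq\delta\,r$.

Now let $L\leq s\leq\delta\,r$. For each integer $0\leq i\leq\delta\,r/s$, choose a power of $\gamma$ that moves $0$ a distance between $4si$ and $4si+L$. These powers carry the ball of radius $s$ to disjoint subsets of the ball of radius $6\,\delta\,r$. Thus $(\delta\,r/s)\,\ell(s)\leq C\,r$, so $\ell(s)\leq C\,s$.

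By \eqref{e:count}, \eqref{e:vol} holds when $r(x)$ is large and $1\leq s\leq\delta\,r(x)/2$. When $s\geq c\,r(x)$, the volumes of $B_s(x)$ and $B_s(p)$ are comparable by Bishop-Gromov. Using this first with $s=\delta\,r(x)/2$ gives \eqref{e:vol} at $p$, and using it again gives the remaining cases.
\end{proof}

\appendix

\section{The Ricci curvature of an invariant metric}\label{a:KK}

The Ricci curvature of \eqref{e:KK} is given by the Kaluza-Klein formulas; see \cite[Section 4]{Lo}. In a $g_X$-orthonormal frame, the vertical, mixed and horizontal parts of $\Ric_{\bar g}\equiv0$ read
\begin{align}
u^{-1}\dv(u\,J)^a{}_b&\equiv\tfrac12\,F^a_{ij}\,F^c_{ij}\,H_{cb}\,,\label{e:ver}\\
\dv(u\,H_{ab}\,F^b)&\equiv0\,,\label{e:mix}\\
(\Ric_{g_X})_{ij}&\equiv(\Hess_f)_{ij}+\tfrac14\Tr(J_iJ_j)+\tfrac12\,H_{ab}\,F^a_{il}\,F^b_{jl}\,.\label{e:hor}
\end{align}
With $|F|^2=H_{ab}F^a_{ij}F^b_{ij}$, the trace of \eqref{e:ver} is
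\begin{equation}\label{e:u}
u^{-1}\Delta u=\Delta f+|df|^2\equiv\tfrac14\,|F|^2\,.
\end{equation}
For $m\geq3$, the conformal change $\hat g=e^{2f/(m-2)}g_X$ gives
\begin{equation}
\Ric_{\hat g}=\Ric_{g_X}-\Hess_f+\frac{df\otimes df-(\Delta f+|df|^2)\,g_X}{m-2}\,.
\end{equation}
Substituting \eqref{e:hor} and \eqref{e:u} gives \eqref{e:ric}. On $1$-forms, the divergence for $\hat g$ is $u^{-2/(m-2)}u^{-1}\dv(u\,\cdot)$. So \eqref{e:u}, \eqref{e:ver} and \eqref{e:mix} give \eqref{e:f} and the divergence equations in \eqref{e:JF}. The other two equations in \eqref{e:JF} follow from the definitions of $J$ and $F$.

\section{Identities for the Green's function}

These computations are from \cite{C} and \cite{CM}, with the error terms retained. The metric is $\hat g$.

Since $\Delta b^{2-m}\equiv0$, we have $\Delta b^2\equiv2m\,w^2$ and $\Tr U\equiv0$. Differentiating $|\nabla b^2|^2=4\,b^2w^2$ gives
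\begin{equation}\label{e:dw}
b\,\nabla w^2=U(\nabla b)\,.
\end{equation}
Using $|\Hess_{b^2}|^2\equiv|U|^2+4m\,w^4$, the Bochner formula for $b^2$ becomes
\begin{equation}
2\,b^2\Delta w^2-(2m-4)\,\langle\nabla b^2,\nabla w^2\rangle\equiv|U|^2+\Ric(\nabla b^2,\nabla b^2)\,.
\end{equation}
Multiplying by $b^{-m}$, we get
\begin{equation}\label{e:colding}
2\,\Delta(Gw^2)\equiv b^{-m}\,\big(|U|^2+\Ric(\nabla b^2,\nabla b^2)\big)\,.
\end{equation}
The Ricci identity for $\nabla b^2$ gives, for tangent vectors $v$ and $v'$,
\begin{equation}\label{e:radial}
R(v,v')\nabla b^2=(\nabla_vU)\,v'-(\nabla_{v'}U)\,v+2\,(\partial_vw^2)\,v'-2\,(\partial_{v'}w^2)\,v\,.
\end{equation}

Finally, suppose that $\Ric=\cO(r^{-3})$. Commuting derivatives shows that $\Delta\Hess_{b^2}-\Hess_{\Delta b^2}$ is a multiple of $R_{ikjl}\,(\Hess_{b^2})_{kl}$, plus terms $\Ric*\Hess_{b^2}$ and $\nabla\Ric*\nabla b^2$. The part $2w^2\hat g$ of the Hessian contributes only another Ricci term. Hence
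\begin{equation}
\Delta U=2m\Hess_{w^2}-2\,(\Delta w^2)\,\hat g+\Rm*U+\cO(r^{-3})\,.
\end{equation}
Using \eqref{e:dw} to express the derivatives of $w^2$ in terms of $U$ gives
\begin{equation}\label{e:ellU}
\Delta U=\cO(r^{-1})*\nabla U+\cO(r^{-2})*U+\cO(r^{-3})\,.
\end{equation}

\end{document}
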